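\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{situation}[theorem]{Situation}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Abar}{\overline{A}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\Ima}{Im}

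\title{Toroidal Compactifications Need Not Be Schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which rational groups of Hermitian type admit a toroidal compactification that is not a scheme: exactly those with a cusp cone of dimension at least three. For Siegel modular varieties we characterize the compactifications that are schemes in terms of the cone decomposition. As an application we prove a converse to Tai's projectivity criterion.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Ash, Mumford, Rapoport and Tai \cite{AMRT} attach a compactification $X_\Sigma$ to every locally symmetric variety $X=\Gamma\backslash D$ and every admissible cone decomposition $\Sigma$. Its local models are toric varieties, which are always schemes. However, they are glued analytically, and the construction only yields a proper algebraic space. The same is true of the arithmetic constructions in \cite{FC,Lan}. Tai proved that $X_\Sigma$ is projective if $\Sigma$ carries a polarization function \cite[Ch.~IV, \S2]{AMRT}. This leaves the question whether $X_\Sigma$ is an algebraic variety for every $\Sigma$. We know of no earlier proof or counterexample.

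In this paper, we answer this question. Let $G$ be an almost simple isotropic $\QQ$-group of Hermitian type, and let $d(G)$ be the largest dimension of the cones attached to its cusps.

\begin{theorem}[Theorem~\ref{thm: general}]\label{thm: intro general}
If $d(G)\leq 2$, then for every neat arithmetic group $\Gamma\subset G(\QQ)$ all toroidal compactifications of $\Gamma\backslash D$ are projective.

If $d(G)\geq 3$, then there is a neat arithmetic group $\Gamma$ such that $\Gamma\backslash D$ has a smooth toroidal compactification, with simple normal crossings boundary, which is not a scheme. If $d(G)\geq 4$, then every neat arithmetic group has this property.
\end{theorem}

The first assertion is an easy consequence of Tai's theorem. The second applies to Siegel modular varieties of genus at least $2$, to Hilbert modular varieties of dimension at least $3$, and to all groups of rational rank at least $2$.

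The obstruction comes from the regular functions on a Zariski neighborhood of a boundary point. These are rational functions on all of $X$, and averaging their logarithms over compact tori produces concave functions on the entire cusp cone. Concavity then restricts the position of a cone of $\Sigma$ relative to its translates. A suitably chosen long and thin cone violates this restriction.

For moduli of abelian varieties the restriction is also sufficient. Let $\Sigma$ be a $\GL_g(\ZZ)$-admissible decomposition of the cone of positive semidefinite $g\times g$ matrices with rational kernel, as in \cite{FC}. For $n\geq3$ let $\Abar_{g,n,\Sigma}$ be the resulting compactification of the moduli space of principally polarized abelian varieties with level $n$ structure. We call $\sigma\in\Sigma$ \emph{exposed at level $n$} if there is a positive definite rational linear form $\lambda$ such that
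\[
\lambda(\gamma v\gamma^t)\geq\lambda(v)\qquad\text{for all } v\in\sigma \text{ and all } \gamma\in\GL_g(\ZZ) \text{ with } \gamma\equiv1 \bmod n,
\]
with equality only if $\gamma v\gamma^t\in\sigma$.

\begin{theorem}[Theorem~\ref{thm: criterion}]\label{thm: intro criterion}
Let $g,n\geq3$. Then $\Abar_{g,n,\Sigma}$ is a scheme if and only if every maximal cone of $\Sigma$ is exposed at level $n$. It is projective if and only if $\Sigma$ admits a polarization function.
\end{theorem}

Thus projectivity does not depend on the level. Being a scheme does.

\begin{theorem}[Theorem~\ref{thm: siegel}]\label{thm: intro siegel}
Let $n\geq3$. The space $\Abar_{g,n,\Sigma}$ is a scheme for all $\GL_g(\ZZ)$-admissible $\Sigma$ if and only if $g\leq2$. For fixed $g$ and $\Sigma$, it is a scheme as soon as $n$ exceeds an explicit bound.
\end{theorem}

The earlier results known to us give sufficient conditions. Tai's criterion was extended to integral models in \cite[Ch.~IV]{Chai}, \cite[Ch.~V, \S5]{FC} and \cite[\S7.3]{Lan}. Pink \cite[Ch.~9]{Pink} studies algebraicity for mixed Shimura varieties, where the decomposition and the level may be refined. The last assertion of Theorem~\ref{thm: intro siegel} should be compared with his results, and we claim only the explicit bound as new. The Poincar\'e series that we use for sufficiency go back to Tai's proof. The averages that we use for necessity are the Ronkin functions from the theory of amoebas \cite{PR}.

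\subsection*{Outline of the paper}
Section~\ref{sec: convexity} derives the convexity condition satisfied at a schematic boundary point. Section~\ref{sec: long} constructs decompositions that violate it and proves Theorem~\ref{thm: intro general}.

In Section~\ref{sec: poincare} we turn to the Siegel case and produce local functions at the strata of an exposed cone. Theorems~\ref{thm: intro criterion} and~\ref{thm: intro siegel} are deduced in Section~\ref{sec: applications}.

\subsection*{Some notation and conventions}
All spaces are over $\CC$. We take $G$ to be simply connected and write $G=\operatorname{Res}_{K/\QQ}G'$, with $G'$ absolutely almost simple and $K$ totally real. Smooth decompositions are those whose cones are spanned by parts of lattice bases. We write $\cone(v,w)=\RR_{\geq0}v+\RR_{\geq0}w$. Groups act on linear forms by $(\gamma m)(y)=m(\gamma^{-1}y)$, and a cocycle satisfies $c(\gamma\delta)=c(\gamma)+\gamma c(\delta)$.

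Following \cite{FHWZ}, a point of an algebraic space is \emph{schematic} if it has an open neighborhood that is a scheme. We use the following consequence of Zariski's main theorem, see \cite[\S4.3]{FHWZ} or \cite[Tag 03XX]{SP}.

\begin{lemma}\label{lem: zmt}
Let $x$ be a closed point of an integral separated algebraic space of finite type. If $x$ is isolated in a fiber of a morphism from a Zariski neighborhood of $x$ to a scheme of finite type, then $x$ is schematic. \qed
\end{lemma}

\section{Convexity at schematic points}\label{sec: convexity}

In this section, we restrict the functions on an affine open subscheme of $X_\Sigma$ to a tube domain at a cusp and read off inequalities between the cones of $\Sigma$.

\subsection{The tube domain at a cusp}
The following facts are taken from \cite[Ch.~III, \S\S4--7]{AMRT}.

\begin{situation}\label{sit: cusp}
Let $\Gamma\subset G(\QQ)$ be neat and arithmetic. A cusp is given by a maximal rational parabolic subgroup $P$. Let $U$ be the center of its unipotent radical, let $N=\Gamma\cap U(\QQ)$, and let $M$ be the dual lattice. The cusp cone $C\subset N_\RR$ is open, homogeneous and self-dual. We fix a cusp for which $C$ has the maximal dimension $d=d(G)$.

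The image $\Lambda$ of $\Gamma\cap P$ in $\GL(N)$ is a neat arithmetic subgroup of $\Aut(C)$. It is finitely generated and acts properly discontinuously on $C/\RR_{>0}$. The space $N_\QQ$ is a $K$-vector space on which $\Lambda$ acts $K$-linearly. Accordingly $C=C_1\times\dots\times C_k$ is a product of $k=[K:\QQ]$ irreducible cones of equal dimension.

A rational Levi subgroup of $P$ gives a realization
\[
D=\{(w,z,t)\mid \Ima w-h_t(z,z)\in C\},\qquad w\in N_\CC,
\]
as a Siegel domain of the third kind. The linear part $G_\ell$ of the Levi subgroup fixes $t$ and acts linearly on $w$ and on $z$. The image $\Lambda_0$ of $\Gamma\cap G_\ell$ has finite index in $\Lambda$. It contains a subgroup of finite index of $\cO_K^\times$, acting by scalars.

For $\Omega\subseteq C$ put $T_\Omega=N\backslash(N_\RR+i\Omega)$, and for $m\in M$ put $q^m=e^{2\pi i m(w)}$. A slice $z=0$, $t=t_0$ defines a $\Lambda_0$-invariant holomorphic map
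\[
\iota\colon T_C\to X.
\]
Let $\sigma\subset\overline C$ be a $d$-dimensional cone of $\Sigma$, and let $o_\sigma$ be the fixed point of its affine toric variety. The sets $T_{y+\operatorname{int}\sigma}$ with $y\in\operatorname{int}\sigma$ are the intersections of the torus with a neighborhood basis of $o_\sigma$. The map $\iota$ extends to an analytic embedding of a neighborhood of $o_\sigma$ into $X_\Sigma$. We denote the image of $o_\sigma$ by $x_\sigma$.
\end{situation}

\subsection{Ronkin functions}

\begin{definition}[Ronkin function]
For a nonzero holomorphic function $h$ on $T_C$ and $y\in C$ put
\[
R_h(y)=-\frac1{2\pi}\int_{N_\RR/N}\log|h(x+iy)|\,dx,
\]
where $dx$ has total mass one.
\end{definition}

We use two standard properties, cf.\ \cite{PR}. First, $R_h$ is concave, because $-R_h(\Ima w)$ is plurisubharmonic. Second, suppose that $h$ has no zero on $T_\Omega$ for a convex open set $\Omega$. Then $h=q^me^{u}$ on $T_\Omega$ with $m\in M$ and $u$ holomorphic. The average of $u$ does not depend on $y$, so $R_h$ is affine on $\Omega$ with slope $m$.

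\begin{proposition}[Convexity]\label{prop: convexity}
Let $\cS$ be a nonempty $\Lambda_0$-stable set of $d$-dimensional cones of $\Sigma$ in $\overline C$. Suppose that the points $x_\sigma$, $\sigma\in\cS$, lie in one affine open subscheme $V\subseteq X_\Sigma$. Then there are forms $\lambda_\sigma\in M$ and a cocycle $b\colon\Lambda_0\to M$ such that:
\begin{enumerate}[(i)]
\item $\lambda_{\gamma\sigma}=\gamma\lambda_\sigma+b(\gamma)$ for all $\gamma\in\Lambda_0$ and $\sigma\in\cS$.
\item For $\sigma,\sigma'\in\cS$ and $v\in\sigma$ we have $\lambda_{\sigma'}(v)\geq\lambda_\sigma(v)$, with equality only if $v\in\sigma'$.
\end{enumerate}
\end{proposition}

\begin{proof}
For each $\sigma\in\cS$ choose a translate $\Omega_\sigma\subset C$ of $\operatorname{int}\sigma$ with $\iota(T_{\Omega_\sigma})\subset V$. Let $\Delta$ be the divisorial part of $X\setminus V$. Then $\iota^*\Delta$ is a $\Lambda_0$-invariant effective divisor on $T_C$ that misses every $T_{\Omega_\sigma}$. The inclusion $T_{\Omega_\sigma}\subset T_C$ is a homotopy equivalence, so the first Chern class of $\iota^*\Delta$ vanishes. As $C$ is convex, $T_C$ is Stein. Hence $\iota^*\Delta$ is the divisor of a holomorphic function $\theta$.

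Let $\lambda_\sigma$ be the slope of $R_\theta$ on $\Omega_\sigma$. It does not depend on the choice of $\Omega_\sigma$, since any two choices meet. For $\gamma\in\Lambda_0$ the function $\theta(w)/\theta(\gamma^{-1}w)$ is a unit on $T_C$. Thus $R_\theta(y)-R_\theta(\gamma^{-1}y)$ is affine on $C$, say with slope $b(\gamma)$. Then $b$ is a cocycle and (i) holds.

By concavity, $R_\theta\leq\lambda_{\sigma'}+\mathrm{const}$ on $C$. Restricting to a ray $y+\RR_{\geq0}v\subset\Omega_\sigma$ gives the inequality in (ii).

For the case of equality, let $m\in M$ be nonnegative on $\sigma'$. Fix a lattice point $u\in\operatorname{int}\sigma'$ and an integer $r>m(u)$. Since $V$ is affine and $\iota$ is an embedding near $o_{\sigma'}$, there is $f\in H^0(V,\cO_V)$ such that $\iota^*f-q^m$ lies in the $r$-th power of the maximal ideal of $o_{\sigma'}$. Let $B\subset\Omega_{\sigma'}$ be a small ball. As $s\to\infty$, we have $\iota^*f-q^m=O(e^{-2\pi rs})$ on $T_{B+su}$, so $\iota^*f/q^m$ tends to $1$ uniformly there.

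The poles of $f$ on $X$ lie on $\Delta$, so $h=\theta^{l}\iota^*f$ is holomorphic on $T_C$ for some $l\geq1$. For large $s$ the function $R_h$ has slope $l\lambda_{\sigma'}+m$ on $B+su$. By concavity,
\[
R_h\leq l\lambda_{\sigma'}+m+\mathrm{const}\quad\text{on } C.
\]
On the other hand, $f$ is bounded near $x_\sigma$. After shrinking $\Omega_\sigma$ we therefore have $R_h\geq l\lambda_\sigma-\mathrm{const}$ on $\Omega_\sigma$. Comparing the two bounds on a ray with direction $v$ gives
\[
l\,(\lambda_{\sigma'}-\lambda_\sigma)(v)+m(v)\geq0.
\]
If $\lambda_{\sigma'}(v)=\lambda_\sigma(v)$, then $m(v)\geq0$ for every such $m$, and so $v\in\sigma'$.
\end{proof}

\begin{corollary}\label{cor: cocycle}
If $x_\sigma$ is schematic, then there is a cocycle $c\colon\Lambda_0\to M$ such that for every $\gamma\neq1$ the form $c(\gamma)$ is nonzero and nonnegative on $\sigma$.
\end{corollary}

\begin{proof}
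Apply Proposition~\ref{prop: convexity} to $\cS=\Lambda_0\sigma$ and put $c(\gamma)=\lambda_{\gamma\sigma}-\lambda_\sigma$. If $c(\gamma)=0$, then $\sigma\subseteq\gamma\sigma$. In that case $\gamma$ stabilizes $\sigma$, so it has finite order and is trivial by neatness.
\end{proof}

\section{Long cones}\label{sec: long}

We now look for a two-dimensional cone that is long enough to contradict Corollary~\ref{cor: cocycle}, but still disjoint from its translates. Such a cone can be completed to an admissible decomposition. We remain in Situation~\ref{sit: cusp}.

\subsection{Obstructed pairs}

\begin{definition}[Obstructed pair]
Let $v,w\in\overline C$. A cocycle $c\colon\Lambda_0\to M_\RR$ is \emph{nonnegative at} $(v,w)$ if $c(\gamma)(v)\geq0$ and $c(\gamma)(w)\geq0$ for all $\gamma$. The pair is \emph{obstructed} if every such cocycle satisfies $c(\gamma)=0$ for some $\gamma\neq1$.
\end{definition}

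By Corollary~\ref{cor: cocycle}, the point $x_\sigma$ is not schematic if $\sigma$ contains an obstructed pair.

\begin{lemma}\label{lem: obstructed}
If $d\geq3$, then the obstructed pairs contain a nonempty open subset of $C\times C$.
\end{lemma}

\begin{proof}
The space of cocycles has finite dimension, so its unit sphere is compact. It therefore suffices to find one pair $(v,w)$ in $\overline C$ at which only the zero cocycle is nonnegative. All nearby pairs then have the same property. In both cases below, $c$ denotes a cocycle that is nonnegative at the chosen pair.

\smallskip
\noindent\textit{Case $K\neq\QQ$:} Choose $u=u_1+\dots+u_k$ with $u_j\in C_j$, and put $v=u_1$ and $w=u-u_1$. By Dirichlet's unit theorem, for each $j$ there is a scalar $\varepsilon_j\in\Lambda_0$ that expands $C_j$ and contracts the other factors. As $\varepsilon_1$ is central, $(\varepsilon_1-1)c(\gamma)=(\gamma-1)c(\varepsilon_1)$. Hence $c(\gamma)=\gamma\lambda-\lambda$ for $\lambda=(\varepsilon_1-1)^{-1}c(\varepsilon_1)$, and nonnegativity reads
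\[
\lambda(\gamma v)\geq\lambda(v),\qquad\lambda(\gamma w)\geq\lambda(w)\qquad(\gamma\in\Lambda_0).
\]
Since $\varepsilon_1^{-i}v$ and $\varepsilon_1^iw$ tend to $0$ as $i\to\infty$, we get $\lambda(u)\leq0$. From $\lambda(\varepsilon_j^i\gamma u)\geq\lambda(u)$ for all $i$ we get $\lambda(\gamma u_j)\geq0$.

The rays through the points $\gamma u_j$ are dense in $C_j$. This is clear if $C_j$ is a ray. Otherwise $\Lambda_0$ contains an irreducible lattice in the semisimple part of $\Aut(C)^0$, and such a lattice projects densely to each of the $k\geq2$ simple factors \cite[Ch.~V]{Rag}. Thus $\lambda\geq0$ on $C$. As $\lambda(u)\leq0$, we conclude that $\lambda=0$.

\smallskip
\noindent\textit{Case $K=\QQ$:} Here $C$ is the cone of a simple Euclidean Jordan algebra \cite{FK}. We have $\Aut(C)^0=\RR_{>0}\times H$ with $H$ simple and noncompact, and $\Lambda_0\cap H$ is a lattice in $H$. Let $e$ be a primitive idempotent and put $A=\RR_{>0}e+\RR_{>0}(1-e)\subset C$. The Peirce decomposition gives an unbounded one-parameter subgroup $(a_t)$ of $H$ that preserves $A$. By Moore's ergodicity theorem \cite{Moore}, there is $h_0\in H$ such that the elements $\gamma h_0a_t$ with $\gamma\in\Lambda_0\cap H$ are dense in $H$. Put $v=h_0e$ and $w=h_0(1-e)$.

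Consider the concave function $\varphi=\inf_\gamma c(\gamma)\colon C\to[-\infty,0]$. It vanishes on $h_0A$, and the cocycle relation gives
\begin{equation}\label{eq: quasi-invariance}
\varphi(\gamma y)=\varphi(y)+c(\gamma)(\gamma y).
\end{equation}
So $\varphi$ is finite and linear on every $\gamma h_0A$. The union of these sets is dense in $C$. By concavity $\varphi$ is finite on $C$, hence continuous. By density again, it is linear on $hA$ for every $h\in H$.

The group $H$ is transitive on $C/\RR_{>0}$, and the stabilizer of $1$ is transitive on the extreme rays of $\overline C$. It follows that $\varphi$ is affine on every segment in $C$ parallel to an extreme ray. Choose a basis of $N_\RR$ consisting of extreme vectors. In these coordinates $\varphi$ is affine in each variable separately, so it is locally a polynomial. Its Hessian is negative semidefinite with zero diagonal, hence zero. Thus $\varphi$ is affine. Being nonpositive and zero on $h_0A$, it vanishes identically. Now \eqref{eq: quasi-invariance} gives $c=0$.
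\end{proof}

\subsection{Embedded pairs}

\begin{definition}[Embedded pair]
Let $\Lambda'\subset\GL(N)$ be an arithmetic subgroup of $\Aut(C)$. A linearly independent pair $(v,w)$ in $C$ is \emph{$\Lambda'$-embedded} if $\cone(v,w)\cap\gamma\cone(v,w)=\{0\}$ for all $\gamma\in\Lambda'\setminus\{1\}$.
\end{definition}

By proper discontinuity, only finitely many $\gamma$ matter in a neighborhood of a given pair. In particular, being embedded is an open condition.

\begin{lemma}\label{lem: embedded}
The $\Lambda'$-embedded pairs are dense in $C\times C$ in each of the following cases:
\begin{enumerate}[(i)]
\item $d\geq4$ and $\Lambda'=\Lambda$.
\item $C$ is the cone of positive definite $g\times g$ matrices, $g\geq3$, and $\Lambda'=\GL_g(\ZZ)/\{\pm1\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to find, for each $\gamma\neq1$, one pair $v,w\in N_\RR$ such that $v,\gamma v,w,\gamma w$ are linearly independent. Indeed, this is a Zariski open condition on the pair.

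\smallskip
\noindent\textit{Case (i):} We first show that $\gamma-a$ has rank at least $2$ for all $a\in\RR$. Otherwise $a$ is an eigenvalue of multiplicity at least $d-1$, so it is a rational unit. By neatness $a=1$ and $\det\gamma=1$, so $(\gamma-1)^2=0$. Then $\gamma^iy=y+i(\gamma-1)y$ for all $i\in\ZZ$, which is impossible as $C$ contains no line.

Suppose that the four vectors are always dependent. Let $v$ not be an eigenvector of $\gamma$, and let $p$ be the projection modulo the plane $E_v=\RR v+\RR\gamma v$. The linear maps $p$ and $p\gamma$ have rank $d-2\geq2$ and take proportional values at every $w$. Hence $p\gamma=ap$ for a scalar $a$. By the rank estimate, $E_v$ is the image of $\gamma-a$. In particular $a$ is an eigenvalue, which leaves finitely many possibilities for $E_v$. This is absurd, since $v\in E_v$ ranges over a dense set.

\smallskip
\noindent\textit{Case (ii):} The element $\gamma$ acts nontrivially on $\mathbb{P}^{g-1}$. For general $x,y\in\RR^g$, the points $x,\gamma x,y,\gamma y$ of $\mathbb{P}^{g-1}$ are distinct and not all collinear. They therefore impose independent conditions on quadrics, and we may take $v=xx^t$ and $w=yy^t$.
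\end{proof}

For $d=3$ general position is not available, and we choose the pair by hand.

\begin{lemma}\label{lem: three}
Suppose that $d=3$. For a suitable neat arithmetic group $\Gamma$ there is a nonempty open set of pairs that are both obstructed and $\Lambda$-embedded. If $K\neq\QQ$, then every neat arithmetic group is suitable.
\end{lemma}

\begin{proof}
It suffices to find a linearly independent pair $(v,w)$ in $\overline C$ such that all nearby pairs are obstructed, and such that $A=\RR_{>0}v+\RR_{>0}w$ lies in $C$ and is disjoint from $\gamma A$ for all $\gamma\in\Lambda\setminus\{1\}$. A small neighborhood of $(v+\epsilon w,w+\epsilon v)$ then has the required properties for small $\epsilon>0$.

\smallskip
\noindent\textit{Case $K\neq\QQ$:} Here $K$ is cubic, $C=\RR_{>0}^3$, and $\Lambda$ consists of totally positive units. Take the pair $v=(1,0,0)$, $w=(0,1,1)$ from the proof of Lemma~\ref{lem: obstructed}. If $\gamma A$ meets $A$, then two conjugates of $\gamma$ agree. Thus $\gamma$ is rational, and so $\gamma=1$.

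\smallskip
\noindent\textit{Case $K=\QQ$:} Here $C/\RR_{>0}$ is the hyperbolic plane. We first arrange that $\Lambda_0=\Lambda$ and that the surface $S=\Lambda\backslash C/\RR_{>0}$ has positive genus.

Among the simple groups of Hermitian type, a three-dimensional cusp cone occurs only for $\Sp_{2g}(\RR)$. So $G$ is the isometry group of a symplectic or quaternionic Hermitian space over $\QQ$. The Levi subgroup grades this space as $V_{-1}\oplus V_0\oplus V_1$. Let $\Gamma$ be the principal congruence subgroup of level $n\geq3$ of a graded lattice. For $\gamma\in\Gamma\cap P$, consider the block diagonal element that has the same diagonal blocks as $\gamma$ on $V_{\pm1}$ and is the identity on $V_0$. It lies in $\Gamma\cap G_\ell$ and acts on $U$ as $\gamma$ does. Hence $\Lambda_0=\Lambda$. As $n$ runs through the multiples of $3$, the surfaces $S$ are Galois covers of a fixed hyperbolic surface, and their groups have trivial intersection. For sufficiently divisible $n$ all ramification indices at the cusps are large, so $S$ has positive genus by the Riemann--Hurwitz formula.

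Choose a nonseparating simple closed geodesic on $S$. In the upper half-plane we may assume that it is the axis of an element $a\in\Lambda$ given by $z\mapsto\kappa z$ with $\kappa>1$. Join its two sides by a simple arc in the complement. Spinning both ends of this arc around the closed geodesic in the direction of $a$ gives a complete simple geodesic on $S$, as in Thurston's construction of spiraling laminations \cite{Thu}. It has two lifts
\[
\ell=\{\operatorname{Re}z=x_1\},\qquad\delta\ell=\{\operatorname{Re}z=x_2\},\qquad x_2<0<x_1,\quad\delta\in\Lambda.
\]
Let $v,w\in\partial C$ represent the endpoints of $\ell$. The geodesic on $S$ is simple and not closed, so $A$ is disjoint from its translates.

Choose coordinates on $N_\RR$ in which the boundary points $x\in\RR$ and $\infty$ are represented by $(x^2,x,1)$ and $(1,0,0)$. Then $a=\operatorname{diag}(\kappa,1,\kappa^{-1})$ fixes $p=(0,1,0)$. For $\beta\in\{1,\delta\}$ consider the nonzero linear forms $m$ satisfying
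\begin{equation}\label{eq: separate}
m(\beta v),\ m(\beta w)\ \geq\ 0\ \geq\ m(a\beta v),\ m(a\beta w).
\end{equation}
Such a form vanishes at $(1,0,0)$, so $m(x^2,x,1)=m(p)x+m_0$ for some $m_0$. This function is nonnegative at $x_i$ and nonpositive at $\kappa x_i$, where $i=1$ for $\beta=1$ and $i=2$ for $\beta=\delta$. Hence $m(p)<0$ if $\beta=1$, and $m(p)>0$ if $\beta=\delta$. By compactness of the unit sphere in $M_\RR$, these conclusions persist for all pairs near $(v,w)$.

Let $c$ be nonnegative at such a pair. The form
\[
m_\beta=c(a\beta)-c(\beta)=\beta\,c(\beta^{-1}a\beta)=-a\beta\,c(\beta^{-1}a^{-1}\beta)
\]
satisfies \eqref{eq: separate} for that pair. It also equals $c(a)+(a-1)c(\beta)$, so $m_1(p)=m_\delta(p)$. Therefore $m_1=0$ or $m_\delta=0$, and the pair is obstructed.
\end{proof}

\subsection{From a pair to a compactification}

In the next lemma the arithmetic group need not be neat. We define $N$ and $\Lambda$ as before.

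\begin{lemma}\label{lem: extend}
Let $d\geq3$, and let $O$ be a nonempty open set of $\Lambda$-embedded pairs. Then there is a smooth $\Gamma$-admissible decomposition that contains $\cone(v,w)$ for some $(v,w)\in O$, and in which no cone has two $\Gamma$-equivalent rays.
\end{lemma}

\begin{proof}
We may assume that $O$ is stable under rescaling each vector by a positive number. Choose $(v,w_0)\in O$ with $v\in N$ primitive. The lattice $N/\ZZ v$ has rank at least $2$, so it has arbitrarily long primitive vectors in directions arbitrarily close to the image of $w_0$. A suitable lift $w\in N$ of such a vector has direction close to that of $w_0$. We obtain $(v,w)\in O$ such that $\cone(v,w)$ is smooth.

Let $\tau$ be the cone spanned by $w$ and a small rational polytope around $v$. Then $v\in\operatorname{int}\tau$, $w\in\partial\tau$ and $\tau\setminus\{0\}\subset C$. The $\Lambda$-translates of $\tau$ meet pairwise only in $0$.

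Start with any admissible decomposition, viewed as a $\Gamma$-invariant decomposition of the union of all cusp cones. After repeated barycentric subdivision, its quotient by $\Gamma$ is a finite simplicial cone complex into which every cone embeds, cf.\ \cite[Ch.~III, \S1]{Bre}. Every rational subdivision of this quotient pulls back to an admissible decomposition. Realize the quotient as a union of coordinate orthants in a real vector space. The images of $\tau$ and of $\RR_{\geq0}w$ are finite unions of rational polyhedral cones. After cutting by finitely many rational hyperplanes, we may thus assume that $\tau$ is a union of cones of the decomposition and that $\RR_{\geq0}w$ is one of its rays.

Now remove the cones meeting $\operatorname{int}\tau$, and insert the cones $\rho+\RR_{\geq0}v$, where $\rho$ runs through the cones in $\partial\tau$. Do the same for all translates of $\tau$. This leaves the decomposition of $\partial\tau$ unchanged, and $C$ is not on the boundary of a larger cusp cone. So the result is admissible. It contains $\cone(v,w)$, and every cone still embeds into the quotient complex. Finally, resolve the quotient complex by star subdivisions that leave its smooth cones intact, as in \cite[Thm.~11.1.9]{CLS}.
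\end{proof}

\begin{theorem}\label{thm: general}
Let $\Gamma\subset G(\QQ)$ be neat and arithmetic, and let $X=\Gamma\backslash D$.
\begin{enumerate}[(i)]
\item If $d(G)\leq2$, then every toroidal compactification of $X$ is projective.
\item Suppose that $d(G)\geq4$, or that $d(G)=3$ and $\Gamma$ is as in Lemma~\ref{lem: three}. Then $X$ has a smooth toroidal compactification with simple normal crossings boundary which is not a scheme.
\end{enumerate}
\end{theorem}

\begin{proof}
For (i), Tai's theorem \cite[Ch.~IV, \S2]{AMRT} requires compatible invariant functions on the cusp cones that are positive, concave, integral and piecewise linear, with the maximal cones as domains of linearity. For $d=1$ their existence is clear. For $d=2$ the field $K$ is quadratic, $C=\RR_{>0}^2$, and $\Lambda$ is an infinite cyclic group of units. There are no rational boundary rays, so we may treat each class of cusps separately. If $v$ generates a ray of $\Sigma$, then the points of $\Lambda v$ lie on a hyperbola. The homogeneous function that equals $1$ on the boundary of their convex hull is concave and bends exactly along the rays through $\Lambda v$. Sum these functions over the finitely many orbits of rays and clear denominators.

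For (ii), Lemmas~\ref{lem: obstructed}, \ref{lem: embedded} and~\ref{lem: three} provide a nonempty open set of obstructed $\Lambda$-embedded pairs. Let $\Sigma$ be given by Lemma~\ref{lem: extend}. Then $X_\Sigma$ is smooth. Its boundary has simple normal crossings, because no cone has two equivalent rays. Some $d$-dimensional cone $\sigma\subset\overline C$ of $\Sigma$ contains an obstructed pair, and $x_\sigma$ is not schematic by Corollary~\ref{cor: cocycle}.
\end{proof}

\section{Local functions via Poincar\'e series}\label{sec: poincare}

In this section, we prove a converse to Proposition~\ref{prop: convexity} for Siegel modular varieties. The method is that of \cite[Ch.~IV, \S2]{AMRT}, applied to a single cone.

From now on $g\geq2$, $n\geq3$, and $\Gamma\subset\Sp_{2g}(\ZZ)$ is the principal congruence subgroup of level $n$. Then $N=n\Sym_g(\ZZ)$, the cone $C$ consists of the positive definite matrices, and
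\[
\Lambda=\Lambda_0=\ker\bigl(\GL_g(\ZZ)\to\GL_g(\ZZ/n)\bigr).
\]
We abbreviate $\gamma v\gamma^t$ to $\gamma v$. A linear form is \emph{positive definite} if it is positive on $\overline C\setminus\{0\}$. We fix a $\GL_g(\ZZ)$-admissible decomposition $\Sigma$, not necessarily smooth. The group $\Sp_{2g}(\ZZ)$ acts on $\Abar=\Abar_{g,n,\Sigma}$. Its orbits on the set of strata correspond to the $\GL_g(\ZZ)$-orbits of cones $\tau\in\Sigma$, and we speak of points \emph{of type} $\tau$. Let $\pi\colon\Abar\to A^*$ be the morphism to the Satake--Baily--Borel compactification.

\subsection{Exposed cones}

\begin{definition}[Exposed cone]
A positive definite form $\lambda\in M_\QQ$ \emph{exposes} $\tau\in\Sigma$ if $\lambda(\gamma v)\geq\lambda(v)$ for all $v\in\tau$ and $\gamma\in\Lambda$, with equality only if $\gamma v\in\tau$. If such a form exists, then $\tau$ is \emph{exposed at level $n$}.
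\end{definition}

It suffices to test the condition on generators of the rays of $\tau$. If $v$ and $\gamma v$ both lie in $\tau$, then $\lambda(\gamma v)=\lambda(v)$ by symmetry. Since $\Lambda$ is normal in $\GL_g(\ZZ)$, being exposed only depends on the $\GL_g(\ZZ)$-orbit of the cone.

\begin{lemma}\label{lem: perturb}
Let $\lambda\in M$ expose $\tau$, and let $m\in M$. Choose $a>0$ with $|m|\leq a\lambda$ on $\overline C$. For $k>a$, $u\in\tau\cap N$ and $\gamma\in\Lambda$, the number
\[
(k\lambda+m)(\gamma u)-k\lambda(u)
\]
equals $m(\gamma u)$ if $\gamma u\in\tau$, and is at least $k-a(\lambda(u)+1)$ otherwise. In particular, every face of $\tau$ is exposed.
\end{lemma}

\begin{proof}
The first case is clear. In the second we have $\lambda(\gamma u)\geq\lambda(u)+1$, so $(k\lambda+m)(\gamma u)\geq(k-a)(\lambda(u)+1)$. If $m$ is nonnegative on $\tau$, then for large $k$ these formulas show that $k\lambda+m$ exposes $\tau\cap m^\perp$.
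\end{proof}

\subsection{The charts at a boundary point}
We recall the local structure of $\Abar$ from \cite[Ch.~III]{AMRT} and \cite{Nam}.

\begin{situation}\label{sit: siegel}
Let $1\leq r\leq g$. Write $N_r,M_r,C_r,\Lambda_r$ for the objects above in size $r$, with $N_r\subseteq N$ and $\Lambda_r\subseteq\Lambda$ as upper left blocks. Write points of the Siegel half-space $\mathbb{H}_g$ as $\left(\begin{smallmatrix}w&z^t\\ z&t\end{smallmatrix}\right)$ with $t\in\mathbb{H}_{g-r}$, and put
\[
Y=\Ima w-(\Ima z)^t(\Ima t)^{-1}(\Ima z).
\]
Let $W$ be the intersection of $\Gamma$ with the unipotent radical of the corresponding parabolic subgroup. Then $W\backslash\mathbb{H}_g$ is the open subset $Y\in C_r$ of a torsor $\cE\to\cB$ under $N_r\otimes\CC^\times$, where $\cB\to\mathbb{H}_{g-r}$ is a family of abelian varieties. The group $\Lambda_r$ acts on $\cE$ over $\mathbb{H}_{g-r}$, and $Y$ is equivariant.

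The functions of weight $\mu\in M_r$ on $\cE$ are the sections of a line bundle $L_\mu$ on $\cB$, which is relatively ample if $\mu$ is positive definite. For such a function $h$, the product $|h|e^{2\pi\mu(Y)}$ descends to a continuous function on $\cB$.

Let $p\in A^*$ be the image of $t_0\in\mathbb{H}_{g-r}$. The stabilizer of $t_0$ in $\Gamma$ is $W\rtimes\Lambda_r$. The variety $A^*$ is normal and its boundary has codimension $g\geq2$. Hence a $\Lambda_r$-invariant holomorphic function on $W\backslash\mathbb{H}_g$, defined for $t$ near $t_0$, gives an element of $\cO^{\mathrm{an}}_{A^*,p}$. The preimage in $\Abar$ of a small neighborhood of $p$ is covered by local isomorphisms from open subsets of the relative torus embeddings $\cE_\tau$, where $\tau\in\Sigma$ lies in $\overline{C}_r$.
\end{situation}

\begin{lemma}\label{lem: rays}
Two rays of $\Sigma$ in $\overline C_r$ define the same boundary divisor of $\Abar$ if and only if they are $\Lambda_r$-equivalent.
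\end{lemma}

\begin{proof}
The boundary divisors correspond to the $\Gamma$-orbits of rays, where all cusp cones are viewed in $\Sym^2(\RR^{2g})$. Suppose that $\delta\in\Gamma$ carries one ray to the other. Let $L\subseteq\ZZ^r$ be the smallest primitive sublattice such that the first ray lies in $\Sym^2(L_\RR)$. Then $\delta|_L\colon L\to\ZZ^r$ is a primitive embedding that is congruent to the inclusion modulo $n$. It suffices to extend it to an element of $\Lambda_r$.

If $L=\ZZ^r$ there is nothing to do. Otherwise extend it to some $\gamma\in\SL_r(\ZZ)$. The pointwise stabilizer of $L$ in $\SL_r$ is a semidirect product of a special linear group and a vector group, so its $\ZZ$-points surject onto its $\ZZ/n$-points. We may therefore multiply $\gamma$ on the right by an element of this stabilizer so that $\gamma\equiv1\bmod n$.
\end{proof}

\subsection{Exposed cones give schematic points}

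\begin{proposition}\label{prop: sufficient}
If $\tau\in\Sigma$ is exposed at level $n$, then every point $x\in\Abar$ of type $\tau$ is schematic.
\end{proposition}

\begin{proof}
We may assume that $\tau\neq0$. After translating by $\Sp_{2g}(\ZZ)$ we are in Situation~\ref{sit: siegel}, with $p=\pi(x)$ and with the relative interior of $\tau$ in $C_r$. We identify an analytic neighborhood of $x$ with a neighborhood of a point of the closed stratum of $\cE_\tau$, and write $\mathfrak m$ for the maximal ideal of this point. Throughout, $t$ stays in a small ball around $t_0$.

Let $\lambda\in M_r$ be the restriction of an integral form exposing $\tau$. Fix a lattice point $u$ in the relative interior of $\tau$. If $\gamma\in\Lambda_r$ and $\gamma u\in\tau$, then $\gamma$ stabilizes $\tau$. It then fixes a point of $C_r$, so it has finite order and is trivial.

\smallskip
\noindent\textit{Step 1: Local coordinates.} Let $I$ be a finite set of generators of the monoid $\tau^\vee\cap M_r$, with $0\in I$. For large $k$ the line bundles $L_{k\lambda+m}$, $m\in I$, are relatively very ample. We can therefore choose functions $h_0,\dots,h_s$ on $\cE$, of weights $\mu_j\in k\lambda+I$, with the following properties. The function $h_0$ has weight $k\lambda$ and generates $L_{k\lambda}$ at the image of $x$ in $\cB$. The entries of $t$ and the quotients $h_j/h_0$, minus their values at $x$, generate $\mathfrak m$.

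By Lemma~\ref{lem: perturb}, we may take $k$ so large that every form
\[
\nu_{j,\gamma}=\mu_j\circ\gamma-k\lambda\qquad(\gamma\in\Lambda_r)
\]
is nonnegative on $\tau$, and that $\nu_{j,\gamma}(u)>\max_{m\in I}m(u)$ for $\gamma\neq1$. The function $(h_j\circ\gamma)/h_0$ has weight $\nu_{j,\gamma}$, so it is holomorphic near $x$. For $\gamma\neq1$ it lies in $\mathfrak m^2$, because any expression of $\nu_{j,\gamma}$ as a sum of elements of $I$ has at least two terms that are positive on $u$.

\smallskip
\noindent\textit{Step 2: Poincar\'e series.} Put
\[
P_j=\sum_{\gamma\in\Lambda_r}h_j\circ\gamma.
\]
We have $|h_j\circ\gamma|\leq\mathrm{const}\cdot e^{-2\pi\mu_j(\gamma Y)}$, with a constant independent of $\gamma$. The forms $\mu_j\circ\gamma$ are distinct lattice points of the cone dual to $C_r$, since $\mu_j$ is positive definite and $\Lambda_r$ is torsion-free. So the series converges locally uniformly for $Y\in C_r$, and $P_j\in\cO^{\mathrm{an}}_{A^*,p}$.

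At the points of $\cE$ near $x$ we have $|h_0|\geq\mathrm{const}\cdot e^{-2\pi k\lambda(Y)}$ and $Y\in Q+\tau$ for a compact set $Q\subset C_r$. Thus $(h_j\circ\gamma)/h_0$ is bounded there by $\mathrm{const}\cdot\sup_Qe^{-2\pi\nu_{j,\gamma}}$, and these bounds are summable. It follows that $P_j/h_0$ is holomorphic at $x$ and congruent to $h_j/h_0$ modulo $\mathfrak m^2$. In particular, $P_0/h_0$ is a unit at $x$, and the functions $t$ and $P_j/P_0$ define an analytic embedding near $x$.

\smallskip
\noindent\textit{Step 3: Algebraic functions.} For a primitive generator $v$ of a ray of $\tau$, let $D_v\subset\Abar$ be its boundary divisor. Let $E$ be the Weil divisor supported on the $D_v$ in which $D_v$ has coefficient $k\lambda(v)$. This is well defined: if $D_v=D_{v'}$, then $v'\in\Lambda_rv$ by Lemma~\ref{lem: rays}, and so $\lambda(v)=\lambda(v')$. Near $x$, the divisor of $h_0$ is $E$.

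Consider the coherent ideal $J=\pi_*\cO(-E)\subset\cO_{A^*}$. By Lemma~\ref{lem: rays}, the branches of $D_v$ over a neighborhood of $p$ are given by the rays through $\Lambda_rv$. Along each of them, $P_j$ vanishes to order at least $\min_\gamma\mu_j(\gamma v)\geq k\lambda(v)$. Proper direct images commute with analytification, so
\[
P_j\in J_p\cdot\cO^{\mathrm{an}}_{A^*,p}.
\]
Let $f_0,\dots,f_l$ generate $J$ on a Zariski neighborhood of $p$. By normality each $f_i/h_0$ is holomorphic at $x$. As $P_0/h_0$ is a unit, so is one of the $f_i/h_0$, say $f_0/h_0$. The rational functions $f_i/f_0$ are then regular on a Zariski neighborhood $V$ of $x$, and we obtain a morphism
\[
(\pi,f_1/f_0,\dots,f_l/f_0)\colon V\to A^*\times\mathbb{A}^l.
\]
Near $x$, the functions $t$ and $P_j/P_0$ are pullbacks of holomorphic functions on the target. By Step~2, the point $x$ is isolated in its fiber. We conclude by Lemma~\ref{lem: zmt}.
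\end{proof}

\section{Applications to moduli of abelian varieties}\label{sec: applications}

We now combine the two directions, keeping the notation of Section~\ref{sec: poincare}.

\subsection{Schematic and projective compactifications}

Recall that a \emph{polarization function} for $\Sigma$ is a $\GL_g(\ZZ)$-invariant function on the support of $\Sigma$ of the form $\psi=\min_\sigma\lambda_\sigma$. Here $\sigma$ runs through the maximal cones, the forms $\lambda_\sigma$ are integral, $\psi$ is positive away from $0$, and $\psi=\lambda_\sigma$ exactly on $\sigma$.

\begin{theorem}\label{thm: criterion}
Let $g\geq3$.
\begin{enumerate}[(i)]
\item For a maximal cone $\sigma\in\Sigma$, the point $x_\sigma$ is schematic if and only if $\sigma$ is exposed at level $n$.
\item The space $\Abar_{g,n,\Sigma}$ is a scheme if and only if every maximal cone is exposed at level $n$.
\item The space $\Abar_{g,n,\Sigma}$ is projective if and only if $\Sigma$ admits a polarization function.
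\end{enumerate}
\end{theorem}

\begin{proof}
The group $\Lambda$ has finite index in $\SL_g(\ZZ)$ and $g\geq3$, so $H^1(\Lambda,M_\QQ)=0$ by \cite[\S16]{BMS}. In Proposition~\ref{prop: convexity} we may therefore subtract one rational form from all the $\lambda_\sigma$ and assume that $\lambda_{\gamma\sigma}=\gamma\lambda_\sigma$. For $v\in\sigma$ we then have
\begin{equation}\label{eq: exposed}
\lambda_\sigma(\gamma v)=\lambda_{\gamma^{-1}\sigma}(v)\geq\lambda_\sigma(v),
\end{equation}
with equality only if $\gamma v\in\sigma$.

We claim that $\lambda_\sigma$ is positive definite. Let $\xi,\eta\in\ZZ^g$ be nonzero with $\eta^t\xi=0$, and put $\gamma=1+n\xi\eta^t\in\Lambda$. For $v\in\operatorname{int}\sigma$, the matrices $i^{-2}\gamma^iv$ tend to a positive multiple of $\xi\xi^t$ as $i\to\infty$. By \eqref{eq: exposed} we get $\lambda_\sigma(\xi\xi^t)\geq0$, so $\lambda_\sigma$ is positive semidefinite. If it were degenerate, we could choose $\xi$ in its kernel. Then $\gamma$ would fix $\lambda_\sigma$, and hence stabilize $\sigma$ by the case of equality in \eqref{eq: exposed}. This is impossible as $\gamma$ has infinite order. Thus $\lambda_\sigma$ exposes $\sigma$.

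Taking $\cS=\Lambda\sigma$ proves necessity in (i) and (ii). Sufficiency follows from Lemma~\ref{lem: perturb} and Proposition~\ref{prop: sufficient}.

Sufficiency in (iii) is Tai's theorem. Conversely, if $\Abar_{g,n,\Sigma}$ is projective, then the finitely many points $x_\sigma$ lie in one affine open subscheme. So we may take for $\cS$ the set of all maximal cones. The function $\min_\sigma\lambda_\sigma$ is $\Lambda$-invariant and positive, and it equals $\lambda_\sigma$ exactly on $\sigma$. Summing its translates under the finite group $\GL_g(\ZZ)/\Lambda$ and clearing denominators gives a polarization function.
\end{proof}

\subsection{Dependence on the genus and the level}

For $g=1$ the compactification is a projective curve. The remaining cases are as follows.

\begin{theorem}\label{thm: siegel}
Let $n\geq3$.
\begin{enumerate}[(i)]
\item The space $\Abar_{2,n,\Sigma}$ is a scheme for every $\GL_2(\ZZ)$-admissible $\Sigma$.
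\item If $g\geq3$, then there is a smooth $\GL_g(\ZZ)$-admissible $\Sigma$ such that $\Abar_{g,n,\Sigma}$ is not a scheme.
\item Suppose that every maximal cone of $\Sigma$ is $\GL_g(\ZZ)$-equivalent to a cone spanned by integral matrices with diagonal entries at most $B$. Then $\Abar_{g,n,\Sigma}$ is a scheme for $n>2\sqrt B$.
\end{enumerate}
\end{theorem}

\begin{proof}
For (i) and (iii) it suffices to show that every maximal cone $\sigma$ is exposed, by Lemma~\ref{lem: perturb} and Proposition~\ref{prop: sufficient}.

\smallskip
\noindent\textit{Part (i):} The group $\Lambda'=\GL_2(\ZZ)/\{\pm1\}$ is a reflection group for the Lorentzian form $\langle\cdot,\cdot\rangle$ that polarizes the determinant. By the reduction theory of binary forms, each closed chamber meets each orbit in the support of $\Sigma$ exactly once.

Let $p$ be the sum of the primitive generators of $\sigma$. Then $p$ and $\sigma$ have the same stabilizer $\Lambda'_p$. Put $\lambda=\langle p,\cdot\rangle$. Let $v\in\sigma$ be a lattice point, and let $u$ be any point of $\Lambda'v$ at which $\lambda$ is minimal. No mirror strictly separates $p$ from $u$, since reflecting $u$ would decrease $\lambda$. No mirror strictly separates $p$ from $v$ either. Indeed, such a mirror would meet $\operatorname{int}\sigma$, so its reflection would stabilize $\sigma$ and fix $p$.

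Hence each of $u$ and $v$ lies in a closed chamber containing $p$. These chambers are permuted transitively by $\Lambda'_p$, so $u\in\Lambda'_pv$. Therefore $u\in\sigma$ and $\lambda(u)=\lambda(v)$. This shows that $\lambda$ exposes $\sigma$.

\smallskip
\noindent\textit{Part (ii):} By Lemmas~\ref{lem: obstructed} and~\ref{lem: embedded}, there is a nonempty open set of pairs that are obstructed for $\Lambda$ and embedded for $\GL_g(\ZZ)/\{\pm1\}$. Apply Lemma~\ref{lem: extend} to the group $\Sp_{2g}(\ZZ)$, and conclude by Corollary~\ref{cor: cocycle}.

\smallskip
\noindent\textit{Part (iii):} We show that the trace exposes a cone spanned by matrices $v$ as in the statement. Write $\|y\|^2=y^tvy$. The rows of $\gamma\in\Lambda$ have the form $e_i+ny_i$ with $y_i\in\ZZ^g$, and the $i$-th diagonal entry of $\gamma v$ is $\|e_i+ny_i\|^2$. If $\|y_i\|=0$, then $y_i$ lies in the kernel of $v$ and this entry is unchanged. Otherwise $\|y_i\|\geq1$, and
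\[
\|e_i+ny_i\|\geq n-\sqrt B>\sqrt B\geq\|e_i\|.
\]
Thus $\operatorname{tr}(\gamma v)\geq\operatorname{tr}(v)$. In the case of equality all $y_i$ lie in the kernel of $v$, so $\gamma v=v$.
\end{proof}

A bound $B$ as in (iii) exists for every $\Sigma$, since there are finitely many orbits of cones. By (i), the Siegel threefolds in Theorem~\ref{thm: general}(ii) necessarily come from decompositions that are not invariant under $\Sp_4(\ZZ)$.

\begin{corollary}
For $g\geq3$ and $\Sigma$ as in Theorem~\ref{thm: siegel}(ii), the Faltings--Chai compactification of level $n$ over $\ZZ[\zeta_n,1/n]$ is not a scheme. Neither is the toroidal compactification of the coarse moduli space $A_g$ defined by $\Sigma$.
\end{corollary}

\begin{proof}
The space $\Abar_{g,n,\Sigma}$ is a base change of the former and is finite over the latter.
\end{proof}

\end{document}
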